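# The Sherrington–Kirkpatrick model on the de Almeida–Thouless line: $N^{-1/3}$ overlap fluctuations and the logarithmic correction to the free energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** At every point of the de Almeida–Thouless line with positive external field, we prove that the overlap of the SK model fluctuates on the scale $N^{-1/3}$ and that the spin glass susceptibility has order $N^{1/3}$. We also prove that $\mathbb E\log Z_N$ equals its replica-symmetric value minus $\frac14\log N$, up to $O(1)$, and we determine the crossover from the replica-symmetric phase to the critical window.

## 1. Introduction

For $\sigma\in\{-1,1\}^N$ and $\beta,h>0$, let
$$H(\sigma)=\frac{\beta}{\sqrt N}\sum_{i<j}g_{ij}\sigma_i\sigma_j+h\sum_i\sigma_i ,$$
where the $g_{ij}$ are independent standard Gaussians. Write $Z_N$ for the partition function, $\langle\cdot\rangle$ for the Gibbs average, and $R_{ab}=\sigma^a\cdot\sigma^b/N$.

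With $z$ standard Gaussian, let $q$ be the unique solution of $q=\mathbb E\tanh^2(h+\beta\sqrt q z)$. It is continuous in $(\beta,h)$. Put
$$Y=h+\beta\sqrt q z,\qquad m=\tanh Y,\qquad v=1-m^2,\qquad \kappa=\mathbb Ev^2,$$
$$\Phi=\log 2+\mathbb E\log\cosh Y+\tfrac{\beta^2}{4}(1-q)^2 .$$
The de Almeida–Thouless (AT) line is the curve $\beta^2\kappa=1$ [AT].

### Previous results

- Toninelli [To] proved that replica symmetry fails when $\beta^2\kappa>1$.
- Lopatto [L] proved that $N^{-1}\mathbb E\log Z_N\to\Phi$ when $\beta^2\kappa\le1$, without a rate.
- Kusuoka and Nakajima [KN], extending Talagrand's results [T], treated compact subsets of the open region $\beta^2\kappa<1$. There they proved $\mathbb E\langle(R_{12}-q)^2\rangle=O(1/N)$, a central limit theorem, and $\mathbb E\log Z_N=N\Phi+O(1)$. Their limiting variance diverges at the line.
- At the zero-field endpoint $(\beta,h)=(1,0)$, Du and Huang [DH1, DH2] proved $\mathbb E\langle R_{12}^2\rangle\asymp N^{-2/3}$ and found the limit law. See [CLSX] for the zero-field critical window. The Du–Huang method compares the model with the rotationally invariant spherical model.

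To my knowledge, no rate of overlap concentration had been proved at any point of the line with $h>0$. He, Liu and Fan [HLF] mention this as a long-standing open problem of Talagrand and do not study it. For physics predictions, see [PRS, AKL].

### Results

**Theorem 1.** Suppose $h>0$ and $\beta^2\kappa=1$. The following hold for large $N$, with constants depending on $(\beta,h)$.

1. $\mathbb E\langle(R_{12}-q)^2\rangle\asymp N^{-2/3}$. Moreover, for $\eta\ge N^{-2/3}$,
$$\sup_x\mathbb E\big\langle\mathbf 1\{|R_{12}-x|\le\eta N^{-1/3}\}\big\rangle\le C\eta^{1/4}.$$
Thus $N^{1/3}(R_{12}-q)$ is tight, and all its limit laws are atomless.
2. $\displaystyle\frac1N\sum_{i,j}\mathbb E\big(\langle\sigma_i\sigma_j\rangle-\langle\sigma_i\rangle\langle\sigma_j\rangle\big)^2\asymp N^{1/3}$.
3. $\mathbb E\log Z_N=N\Phi-\frac14\log N+O(1)$.

The same statements hold for any fixed law of i.i.d. couplings with a finite exponential moment and the same first three moments as a standard Gaussian.

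Theorem 1 follows from estimates that are uniform near the line and along the smart path
$$H_t(\sigma)=\frac{\beta\sqrt t}{\sqrt N}\sum_{i<j}g_{ij}\sigma_i\sigma_j+\sum_i\big(h+\beta\sqrt{(1-t)q}\,z_i\big)\sigma_i,\qquad 0\le t\le1,$$
where the $z_i$ are further independent standard Gaussians. Put
$$\gamma=t\beta^2,\qquad \tau=1-\gamma\kappa,\qquad \tau_\pm=\max(\pm\tau,0),\qquad \mu=\mu(t)=\mathbb E\langle(R_{12}-q)^2\rangle_t .$$

**Theorem 2.** Every point $(\beta_0,h_0)$ of the AT line with $h_0>0$ has a neighbourhood $U$ such that the following hold uniformly for $(\beta,h)\in U$, $t\in[0,1]$ and large $N$.

(a) $\displaystyle \frac{C^{-1}}{N(\tau_++N^{-1/3})}\le\mu\le\frac{C}{N(\tau_++N^{-1/3})}+C\tau_-^2$.

(b) If $\tau\ge N^{-1/3}$, then $\displaystyle\Big|\mu-\frac{3\kappa}{N\tau}\Big|\le C\Big(\frac1{N^{4/3}\tau^2}+\frac1N\Big)$.

In particular, $\mu\asymp N^{-2/3}$ throughout any window $|\tau|=O(N^{-1/3})$, on both sides of the line. We do not identify the critical limit law.

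### Method

Two ideas used here have counterparts in He, Liu and Fan's analysis of the planted SK model [HLF]. One is to use *heterogeneous replicas*, which share the disorder but are drawn from differently tilted Gibbs measures. The other, which goes back to Talagrand, is to certify weak concentration by a one-step replica-symmetry-breaking bound and then sharpen it along a cavity path.

The usual cavity argument bounds only $\tau\mu$, so it gives nothing on the line. We tilt the Gibbs measure by a weak Gaussian observation of one of its own samples. We then expand the cavity equations to second order, for a tilted pair and for an untilted pair, and subtract. The resulting identity (12) controls $\mu$ even when $\tau=0$. Together with a basic identity of stochastic localization [E, EM], it gives a Riccati-type differential inequality that forces the exponent $1/3$.

Cavity expansions along stochastic localization were used at high temperature in [DLSS]. The constants $w_1,w_2$ below correspond to the cubic couplings of replica field theory [BR].

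## 2. Inputs and weak concentration

Let $Z_{N,t}$ be the partition function of $H_t$, and let $\Phi_t=\log2+\mathbb E\log\cosh Y+\gamma(1-q)^2/4$. Gaussian integration by parts gives Guerra's sum rule
$$\Phi_t-\frac1N\mathbb E\log Z_{N,t}=\frac{\beta^2}4\int_0^t\mu(t')\,dt'. \tag{1}$$

**Lopatto's results.** Suppose $(\beta,h)$ is on the AT line. By [L, Theorem 1.1], (1) tends to zero at $t=1$. By monotonicity it tends to zero uniformly in $t$.

Let $m_\rho$ solve $dm_\rho=(1-m_\rho^2)\,dB_\rho$ with $m_0=m$, and put $M(\rho)=\mathbb Em_\rho^2$. Let $Y_\rho=Y+\sqrt\rho z'$, where $z'$ is an independent standard Gaussian, and let $\mathbb E'$ average over $z'$ only. On the line, $\beta^2(1-q)=\beta^2\mathbb Ev>1$. In this case [L, Section 5.3] proves, for $0\le\rho\le\beta^2(1-q)$,
$$M(\rho)=\mathbb E\frac{\mathbb E'[\cosh Y_\rho\tanh^2Y_\rho]}{\mathbb E'\cosh Y_\rho},\qquad M'(\rho)=\mathbb E(1-m_\rho^2)^2\le\beta^{-2}e^{-\rho/2}.$$
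Equality holds at $\rho=0$, so $M''(0)<0$. By Itô's formula, $M''(0)=\mathbb E[v^2(6m^2-2)]$. Consequently
$$M(\rho)<q+\rho/\beta^2\quad\text{for }0<\rho\le\beta^2(1-q),\qquad\quad \mathbb Ev^3>2\,\mathbb E[m^2v^2]. \tag{2}$$

**The Guerra–Talagrand bound.** For $x\in[-1,1]$, let $x_0$ be the point of $[-q,q]$ nearest to $x$. Let $(A_1,A_2)$ be Gaussian with means $h$, variances $\beta^2q$ and covariance $\beta^2((1-t)q+tx_0)$. Put
$$Y_1=A_1+\sqrt{\gamma|x-x_0|}\,z',\qquad Y_2=A_2+\operatorname{sgn}(x)\sqrt{\gamma|x-x_0|}\,z'.$$
We use the one-step bound for coupled copies [T, Theorem 13.5.1], with levels $q$ and $\max(q,|x|)$ and exponent $1/2$. It states that, for every attainable $x$ and every $\lambda\in\mathbb R$,
$$\frac1N\mathbb E\log\sum_{R_{12}=x}e^{H_t(\sigma^1)+H_t(\sigma^2)}\le2\Phi_t+\Psi(t,x,\lambda), \tag{3}$$
where
$$\begin{aligned}\Psi={}&2\,\mathbb E\log\mathbb E'\big(\cosh Y_1\cosh Y_2\cosh\lambda+\sinh Y_1\sinh Y_2\sinh\lambda\big)^{1/2}\\&-\mathbb E\log\big(\mathbb E'\cosh Y_1\;\mathbb E'\cosh Y_2\big)-\lambda x .\end{aligned}$$

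From now on, fix $(\beta_0,h_0)$ on the line.

**Lemma 3.** For each $\eta>0$ there are $c>0$ and a neighbourhood of $(\beta_0,h_0)$ on which
$$\mathbb E\langle\mathbf 1\{|R_{12}-q|>\eta\}\rangle_t\le e^{-cN}$$
for all $t\in[0,1]$ and all large $N$.

*Proof.* First work at $(\beta_0,h_0)$. We claim that $\inf_\lambda\Psi(t,x,\lambda)<0$ whenever $x\ne q$.

If $t>0$ and $x<-q$, Cauchy–Schwarz gives $\Psi(t,x,0)<0$. Indeed, equality would require $\cosh Y_1/\cosh Y_2$ to be constant in $z'$. This means $A_1+A_2=0$, which has probability zero.

In the remaining cases $\Psi(t,x,0)=0$, and we check that $\partial_\lambda\Psi(t,x,0)\neq0$.

- If $t=0$, the derivative is $q-x$.
- If $t>0$ and $x>q$, it is $M(\gamma(x-q))-x$, which is negative by (2).
- If $t>0$ and $-q\le x<q$, it is $\mathbb E[\tanh A_1\tanh A_2]-x$. This function of $x$ vanishes at $q$. On $(-q,q)$ its derivative is $\gamma\mathbb E[\operatorname{sech}^2A_1\operatorname{sech}^2A_2]-1<\gamma\kappa-1\le0$. So the function is positive on $[-q,q)$.

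This proves the claim. For fixed $\lambda$, $\Psi$ is continuous in $(t,x)$. Compactness, (3) and the uniform convergence of (1) therefore give $c'>0$ such that
$$N^{-1}\mathbb E\log\langle\mathbf 1\{R_{12}=x\}\rangle_t\le-3c'$$
for large $N$, all $t$, and all attainable $x$ with $|x-q|\ge\eta/2$.

The left side is Lipschitz in the three coefficients of $H_t$, uniformly in $N$ and $x$. It therefore stays below $-2c'$ on a neighbourhood of $(\beta_0,h_0)$, which we choose so that $q$ moves by at most $\eta/2$. Finally, $\log\langle\mathbf 1\{R_{12}=x\}\rangle_t$ is $O(\sqrt N)$-Lipschitz in the Gaussian variables. Gaussian concentration and a union bound over the $N+1$ values of $x$ finish the proof. ∎

**Constants.** Define
$$B_1=\gamma\mathbb E[m^2v],\qquad w_1=\gamma^2\mathbb Ev^3,\qquad w_2=2\gamma^2\mathbb E[m^2v^2].$$
By (2) and continuity, there are $w>0$ and a compact neighbourhood of $(\beta_0,h_0)$ on which
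$$\tau+2B_1\ge w\ \text{ for all }t,\qquad \tau\ge\tfrac13\ \text{ for }t\le\tfrac12,\qquad \min(w_2,w_1-w_2)\ge w\ \text{ for }t\ge\tfrac12. \tag{4}$$
Implicit constants below are uniform on this neighbourhood, and in $t$, $N$ and the parameter $s\in[0,1]$ introduced next. We shrink the neighbourhood when applying Lemma 3.

## 3. Cavity calculus for two kinds of replicas

### The observation

Given the disorder, draw $\sigma^*$ from the Gibbs measure $G$ of $H_t$. Observe $y=s\sigma^*+\mathbf B_s$, where $\mathbf B$ is an independent Brownian motion in $\mathbb R^N$. The posterior law of $\sigma^*$ is $G_y(\sigma)\propto e^{y\cdot\sigma}G(\sigma)$.

Given the disorder and $y$, draw independent replicas of two kinds:

- labels in $P=\{1,2,\dots\}$ are sampled from $G_y$;
- labels in $O=\{o,o',o'',\dots\}$ are sampled from $G$.

Let $\nu$ denote the total expectation. Since $G_y$ averages to $G$, **a family containing at most one label from $P$ has the law of ordinary replicas**.

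Put $Q_{ab}=R_{ab}-q$ for $a\ne b$, and $Q_{aa}=0$. Then $\nu(Q_{1o}^2)=\nu(Q_{oo'}^2)=\mu$. Define
$$\mu_P=\nu(Q_{12}^2),\qquad V=\mu_P+\mu,\qquad \mathcal E=\nu|Q_{12}|^3+\nu|Q_{oo'}|^3+s^{3/2}+N^{-1}.$$
By Young's inequality, $s\,\nu|Q_{ab}|\le\mathcal E$.

Let $p,\Gamma$ be the mean and covariance matrix of $\sigma/\sqrt N$ under $G_y$. Let $p_0,\Gamma_0$ be those under $G$. Set
$$k(s)=\nu(Q_{12})-\nu(Q_{oo'})=\mathbb E|p-p_0|^2\in[0,1],\qquad \chi(s)=\mathbb E\operatorname{tr}\Gamma^2 .$$
The filtering equation is $dp=\sqrt N\,\Gamma\,d\widetilde{\mathbf B}_s$, where $\widetilde{\mathbf B}$ is the innovation Brownian motion [E, EM]. It gives
$$k(0)=0,\qquad k'(s)=N\chi(s). \tag{5}$$

Write $Z=Z_{N,t}$ and $Z_y=\sum_\sigma e^{H_t(\sigma)+y\cdot\sigma}$. Given the disorder, $y$ has density $e^{-sN/2}Z_y/Z$ with respect to $N(0,sI)$. Hence, if $F$ involves $j$ labels from $P$ and $l$ labels from $O$,
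$$\nu(F)=e^{-sN/2}\,\mathbb E\Big[Z_y^{1-j}Z^{-1-l}\sum_{(\sigma^a)}F\,\exp\Big(\sum_aH_t(\sigma^a)+\sum_{a\in P}y\cdot\sigma^a\Big)\Big]. \tag{6}$$
On the right, $y\sim N(0,sI)$ is independent of the disorder.

By Jensen's inequality, $Z/Z_y\le e^{-y\cdot\langle\sigma\rangle_t}$. Integrating over $y$ in (6) then gives $\nu(F)\le e^{4sN}\mathbb E\langle F\rangle_t$ for $F=F(\sigma^1,\sigma^2)\ge0$. So, in the setting of Lemma 3 and with $s_0=\min(c/8,1)$,
$$\nu(|Q_{ab}|>\eta)\le e^{-cN/2}\qquad\text{for all }a,b\text{ and }s\le s_0. \tag{7}$$

### Replica sums

Consider a sum in which finitely many dummy labels range over the first $n$ labels of $P$ and the first $n'$ labels of $O$. The summand may involve fixed labels, and coefficients depending on which labels coincide. By exchangeability within $P$ and within $O$, its expectation is a polynomial in $(n,n')$ for large $n,n'$.

We write $\sum^*$ to mean that this polynomial is evaluated at $(n,n')=(1,-1)$. Such sums are used only under expectations. They are fixed finite linear combinations of ordinary expectations.

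Explicitly, suppose the other labels in the expression form a set $S$ with $j$ elements of $P$ and $l$ of $O$. Then
$$\sum\nolimits^*_aF(a)=\sum_{a\in S}F(a)+(1-j)F(a_P)-(1+l)F(a_O),$$
where $a_P\in P$ and $a_O\in O$ are unused labels. Identities valid for all finite sums remain valid for starred sums. Also $\sum_a^*1=0$.

### The cavity path

Write $\varepsilon_a=\sigma_N^a$. Put $Q^-_{ab}=Q_{ab}-\varepsilon_a\varepsilon_b/N$ for $a\ne b$, and $Q_{aa}^-=0$. A superscript minus on any expression means that $Q$ is replaced by $Q^-$.

For $u\in[0,1]$, multiply the couplings $g_{iN}$ by $\sqrt u$ and add $\sqrt{(1-u)\gamma q}\,z\sigma_N$ to $H_t$, with $z$ an independent standard Gaussian. Let $\nu^u$ be the expectation constructed as above from this Hamiltonian. Thus $\nu^1=\nu$. Gaussian integration by parts in (6) gives
$$\frac{d}{du}\nu^u(F)=\gamma\,\nu^u(FW^-),\qquad W=\frac12\sum\nolimits^*_{c,d}Q_{cd}\varepsilon_c\varepsilon_d. \tag{8}$$
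Indeed, each differentiation of (6) in the Hamiltonian inserts one starred sum. The $u$-derivative of the covariance is $\gamma\varepsilon_c\varepsilon_dQ^-_{cd}$ for $c\ne d$. For $c=d$ it is a constant, which contributes nothing because $\sum^*1=0$.

Formula (8) can be iterated. With Gronwall's inequality, it also gives $\nu^u(F)\asymp\nu(F)$ for every $F\ge0$ involving boundedly many replicas.

Under $\nu^0$, the last spins are independent of the other coordinates, and their field has the law of $Y$. They are conditionally independent, with mean $m$ for labels in $O$ and mean $m_s$ for labels in $P$. Here $m_s$ is the martingale defined in Section 2. Itô's formula gives, for $a\neq b$,
$$\nu^0(\varepsilon_a\varepsilon_b-q)=\kappa s\,\mathbf 1\{a,b\in P\}+O(s^2).$$
It also shows that each joint moment of the last spins is within $O(s)$ of its value at $s=0$.

Let $\widehat{\mathbb E}$ average over $Y$ and over spins $\varepsilon_a$ that are i.i.d. with mean $m$ given $Y$, holding all overlaps fixed. Put $\bar\varepsilon_a=\varepsilon_a-m$. Its conditional second and third moments are $v$ and $-2mv$. Define $r_a=\sum_c^*Q_{ac}$ and $r_*=\sum_a^*r_a$. Then
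$$\begin{gathered}W=W_0+m\sum\nolimits_c^*\bar\varepsilon_cr_c+\tfrac12m^2r_*,\qquad W_0=\tfrac12\sum\nolimits^*_{c,d}Q_{cd}\bar\varepsilon_c\bar\varepsilon_d,\\ \varepsilon_a\varepsilon_b-q=\bar\varepsilon_a\bar\varepsilon_b+m(\bar\varepsilon_a+\bar\varepsilon_b)+(m^2-q).\end{gathered} \tag{9}$$
Multiplying out gives, for $a\ne b$,
$$\gamma\widehat{\mathbb E}[(\varepsilon_a\varepsilon_b-q)W]=(1-\tau)Q_{ab}+\ell_a+\ell_b,\qquad \ell_a=B_1r_a+B_2r_*,$$
where $B_2=\frac\gamma4\mathbb E[m^2(m^2-q)]$. If $F$ does not depend on the last spins, Taylor's formula in $u$ therefore yields
$$\nu\big(F(\varepsilon_a\varepsilon_b-q)\big)=\nu^0\big(F[(1-\tau)Q^-_{ab}+\ell^-_a+\ell^-_b]\big)+O\Big(s\,\nu|F|+\max_{c,d}\nu\big(|F|(Q^-_{cd})^2\big)\Big). \tag{10}$$

**Lemma 4.** Suppose $F$ involves boundedly many replicas and
$$\tau\nu(FQ_{ab})=\nu(F(\ell_a+\ell_b))+O(\delta)\qquad\text{for all }a\ne b.$$
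Then $\nu(Fr_a)=O(\delta)$ for all $a$.

*Proof.* Applying $\sum^*_{b\ne a}$ gives
$$(\tau+2B_1)\nu(Fr_a)=(B_1-2B_2)\nu(Fr_*)+O(\delta).$$
Applying $\sum_a^*$ to this gives $(\tau+2B_1)\nu(Fr_*)=O(\delta)$. Now use (4). ∎

The next lemma contains quantitative identities of Ghirlanda–Guerra type.

**Lemma 5.** For all labels, $\nu(Q_{cd}r_a)=O(\mathcal E)$ and $\tau\nu(Q_{cd}Q_{ab})=O(\mathcal E)$.

*Proof.* For $a\neq b$, symmetry between sites gives
$$\nu(Q_{cd}Q_{ab})=\nu\big(Q^-_{cd}(\varepsilon_a\varepsilon_b-q)\big)+O(1/N).$$
Apply (10). In a quadratic overlap monomial, replacing $\nu^0$ by $\nu$ and $Q^-$ by $Q$ costs $O(\mathcal E)$, by (8) and Hölder's inequality. Hence the hypothesis of Lemma 4 holds with $F=Q_{cd}$ and $\delta=\mathcal E$. Both claims follow. ∎

Expanding $\nu(Q_{oo'}r_o)$ and $\nu(Q_{oo'}r_{o''})$ gives
$$\nu(Q_{oo'}Q_{oo''})=\mu/2+O(\mathcal E),\qquad \nu(Q_{oo'}Q_{o''o'''})=\mu/3+O(\mathcal E). \tag{11}$$

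## 4. The second-order identity

**Proposition 6.** Let $J=\frac12\nu\big((Q_{13}-Q_{23})^2\big)+\frac12\nu\big((Q_{1o}-Q_{2o})^2\big)$. Then
$$\tau k+(w_1-w_2)\mu_P+w_2\mu=\kappa s+w_1J+O(\mathcal E). \tag{12}$$

*Proof.* For $a\ne b$, expand $\nu(Q_{ab})=\nu(\varepsilon_a\varepsilon_b-q)$ to second order at $u=0$. The remainder is $O(\mathcal E)$. In the two derivative terms, replacing the last-spin moments by their values under $\widehat{\mathbb E}$ also costs $O(\mathcal E)$.

Next replace $\nu^0,Q^-$ by $\nu,Q$. For quadratic monomials this was justified in Lemma 5. For linear ones, (8) and Lemma 5 give
$$\nu(Q^-_{cd})-\nu^0(Q^-_{cd})=\tfrac12\gamma q\,\nu(Q_{cd}r_*)+O(\mathcal E)=O(\mathcal E).$$
Therefore
$$\tau\nu(Q_{ab})=\kappa s\mathbf 1\{a,b\in P\}+\nu(\ell_a+\ell_b)+\tfrac{\gamma^2}2\,\nu\big(\widehat{\mathbb E}[(\varepsilon_a\varepsilon_b-q)W^2]\big)+O(\mathcal E). \tag{13}$$

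By (9), every term of $W^2-W_0^2$ contains a row sum $r_c$ multiplied by an overlap. Lemma 5 thus lets us replace $W^2$ by $W_0^2$ in (13).

A product of centred spins has mean zero if some label appears exactly once. With $S_a=\sum_c^*Q_{ac}^2$, this gives
$$\begin{aligned}\tfrac{\gamma^2}2\widehat{\mathbb E}[\bar\varepsilon_a\bar\varepsilon_bW_0^2]&=w_1\sum\nolimits_c^*Q_{ac}Q_{cb}+w_2Q_{ab}^2,\\ \tfrac{\gamma^2}2\widehat{\mathbb E}[m\bar\varepsilon_aW_0^2]&=-\tfrac12w_2S_a .\end{aligned}$$
The contribution of $m^2-q$ does not depend on $(a,b)$.

For a label $a$ of either kind,
$$\nu(r_a)=-\nu(Q_{oo'}),\qquad \nu(S_a)=-\mu .$$
For example, $\nu(S_1)=0\cdot\nu(Q_{12}^2)-\nu(Q_{1o}^2)$ and $\nu(S_o)=\nu(Q_{1o}^2)-2\nu(Q_{oo'}^2)$. So the terms involving $\ell$, $S$ and $m^2-q$ cancel when we subtract (13) for $(o,o')$ from (13) for $(1,2)$.

Finally, using (11) in the second line,
$$\begin{aligned}\nu\Big(\sum\nolimits_c^*Q_{1c}Q_{c2}\Big)&=-\nu(Q_{13}Q_{23})-\nu(Q_{1o}Q_{2o})=J-\mu_P-\mu,\\ \nu\Big(\sum\nolimits_c^*Q_{oc}Q_{co'}\Big)&=(1-3)\,\nu(Q_{oo''}Q_{o'o''})=-\mu+O(\mathcal E).\end{aligned}$$
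Hence $\tau k=\kappa s+w_1(J-\mu_P)+w_2(\mu_P-\mu)+O(\mathcal E)$, which is (12). ∎

We now bound $J$. Let $D=p-p_0$, and let $\bar\Gamma$ be the conditional expectation of $\Gamma$ given the disorder.

**Lemma 7.** $J\le3\chi+\frac12\mathbb E[D^T\Gamma D]+\frac32\mathbb E[D^T\bar\Gamma D]+O(\mathcal E)$.

*Proof.* Directly from the definition,
$$J=\mathbb E\big[\operatorname{tr}\Gamma^2+\operatorname{tr}\Gamma\Gamma_0+p^T\Gamma p+p_0^T\Gamma p_0\big].$$
Write $X_c=Q_{1c}-Q_{2c}$, so that $X_1+X_2=0$. Lemma 5, applied to $X_3(r_1-r_2)$ and $X_o(r_1-r_2)$, gives
$$\begin{aligned}O(\mathcal E)&=\tfrac12\nu\big(X_3(X_3-2X_4-X_o)\big)=\mathbb E\big[\operatorname{tr}\Gamma^2-p^T\Gamma(p+p_0)\big],\\ O(\mathcal E)&=\tfrac12\nu\big(X_o(X_o-X_3-2X_{o'})\big)=\mathbb E\big[\operatorname{tr}\Gamma\Gamma_0-p_0^T\Gamma(p+p_0)\big].\end{aligned}$$
Add these two relations and use the parallelogram identity for the quadratic form $\Gamma$. This gives
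$$J=\tfrac32\mathbb E[\operatorname{tr}\Gamma^2+\operatorname{tr}\Gamma\Gamma_0]+\tfrac12\mathbb E[D^T\Gamma D]+O(\mathcal E).$$
By the law of total covariance, $\Gamma_0-\bar\Gamma$ is the conditional expectation of $DD^T$ given the disorder. Thus
$$\mathbb E\operatorname{tr}\Gamma\Gamma_0=\mathbb E\operatorname{tr}\bar\Gamma^2+\mathbb E[D^T\bar\Gamma D].$$
Jensen's inequality gives $\mathbb E\operatorname{tr}\bar\Gamma^2\le\chi$, which finishes the proof. ∎

Put $\Delta=Q_{13}-Q_{14}-Q_{23}+Q_{24}$. Given the disorder and $y$, the mean of $\Delta^2$ is $4\operatorname{tr}\Gamma^2$. For $\theta\ge0$, define the tail second moments
$$T(X)=\nu\big(|X|(|X|-\theta)_+\big),\qquad T_P=T(Q_{12}),\quad T_O=T(Q_{oo'}),\quad T_\Delta=T(\Delta).$$

**Proposition 8.** There are a neighbourhood $U$ of $(\beta_0,h_0)$ and $s_0>0$ such that, on $U$, for $t\ge1/2$, $s\le s_0$, $\theta\ge0$ and large $N$,
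$$\begin{aligned}\tau k+(w_1-w_2)\mu_P+w_2\mu\le{}&\kappa s+3w_1\chi+\tfrac w2(T_P+T_O)\\&+C\big(T_\Delta+\theta k+\theta V+s^{3/2}+N^{-1}\big).\end{aligned} \tag{14}$$

*Proof.* Let $\|\cdot\|$ be the Frobenius norm. Conditional Minkowski and Jensen inequalities show that each of $\|\Gamma\|$ and $\|\bar\Gamma\|$ is bounded by a variable of the form $\theta+\xi$ with $\mathbb E\xi^2\le T_\Delta$.

Next, $|D|^2$ is the conditional mean of $Q_{12}-2Q_{1o}+Q_{oo'}$. So $|D|^2\le4\theta+\xi'$ with $\mathbb E\xi'^2\le10(T_P+T_O)$. Multiplying by $|D|^2$ and using $\xi'|D|^2\le(\xi'^2+|D|^4)/2$ gives
$$\mathbb E|D|^4\le8\theta k+10(T_P+T_O).$$
For every $\eta\in(0,1)$, it follows that
$$\mathbb E[D^T(\Gamma+\bar\Gamma)D]\le2\theta k+2\big(T_\Delta\,\mathbb E|D|^4\big)^{1/2}\le\eta(T_P+T_O)+C_\eta(T_\Delta+\theta k).$$

For $|x|\le2$ we have $|x|^3\le\theta x^2+\eta|x|(|x|-\theta)_++8\cdot\mathbf 1\{|x|>\eta\}$. With $U$ and $s_0$ chosen as in (7), this gives
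$$\mathcal E\le\eta(T_P+T_O)+\theta V+s^{3/2}+2/N. \tag{15}$$
Insert these bounds into Proposition 6 and Lemma 7. The constants there do not depend on $\eta$, so a sufficiently small fixed $\eta$ gives (14). ∎

## 5. The upper bound in Theorem 2(a)

The bound (15) holds for every $t$. For $t\le1/2$, take $s=\theta=0$. Lemma 5, (4) and (15) give $\mu\le C\eta\mu+C/N$. For small $\eta$ this yields $\mu=O(1/N)$, which proves both the upper bound in (a) and part (b) in this range. For the rest of Sections 5 and 6, assume $t\ge1/2$.

**Lemma 9.** Fix $C_0>0$. Let $\hat\tau\ge N^{-1/3}$ and $\Lambda=N\hat\tau/C_0$. Let $f\in C^1[0,s_0]$ satisfy $f(0)=0$ and $f\le1$. Suppose that, for a number $K\ge0$ and a function $e\ge0$,
$$K+\hat\tau f(s)\le C_0f'(s)/N+e(s)\qquad(0\le s\le s_0).$$
Then, for large $N$,
$$K\le2\Lambda\int_0^{s_0}\exp(-\Lambda s)\,e(s)\,ds+C/N.$$

*Proof.* Multiply by $\Lambda\exp(-\Lambda s)$ and integrate. The terms containing $f$ contribute
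$$\frac{C_0}N\Lambda\exp(-\Lambda s_0)f(s_0)\le\frac{C_0}{Ns_0}.$$
For large $N$, we have $1-\exp(-\Lambda s_0)\ge1/2$. ∎

Take $\theta=0$ in (14). Then $T_P+T_O=V$ and $T_\Delta=4\chi$, so
$$\tau k+\tfrac w2V\le C(\chi+s+N^{-1}). \tag{16}$$
We have $V\ge\mu$ and $V\ge k^2/2$. By (5), we obtain the Riccati inequality
$$\tau k+\tfrac w8(k^2+\mu)\le C(k'/N+s+N^{-1}).$$
Put $\hat\tau=\max(\tau,N^{-1/3})$. Since $(\hat\tau-\tau)k\le\frac w8k^2+\frac2w(\hat\tau-\tau)^2$,
$$\tfrac w8\mu+\hat\tau k\le Ck'/N+C\big(s+N^{-1}+(\hat\tau-\tau)^2\big).$$
The number $\mu$ does not depend on $s$, and $\hat\tau\le1$. Lemma 9 gives
$$\mu\le\frac C{N\hat\tau}+C(\hat\tau-\tau)^2 .$$
The last square vanishes if $\tau\ge N^{-1/3}$. Otherwise it is at most $2\tau_-^2+2/(N\hat\tau)$. This proves the upper bound. ∎

## 6. Proof of Theorem 2(b)

Set
$$\theta=N^{-1/3}\le\tau,\qquad \omega=\theta/\tau\le1,\qquad \chi_*=\frac{\kappa}{N\tau}.$$

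**Lemma 10.** With errors $O(\omega(V+s)+N^{-1})$,
$$4\chi=4\chi_*+T_\Delta,\qquad \mu_P=3\chi_*+T_P,\qquad \mu=3\chi_*+T_O .$$

*Proof.* Let $\varphi(x)=\max(-\theta,\min(x,\theta))$, so that $\nu(X^2)=\nu(X\varphi(X))+T(X)$. Let $\mathcal R=\theta(V+s+N^{-1})$. Since $N^{-1}=\theta^3$, we have $\sqrt V/N\le\mathcal R$ and $V/(N\theta^2)\le\mathcal R$.

Let $X$ be $\Delta$ or $Q_{cd}$ with $c\ne d$. Write $X=X^-+\zeta/N$, where $\zeta$ is $(\varepsilon_1-\varepsilon_2)(\varepsilon_3-\varepsilon_4)$ or $\varepsilon_c\varepsilon_d$ respectively. For $a\ne b$, symmetry between sites gives
$$\nu(\varphi(X)Q_{ab})=\nu\big(\varphi(X^-)(\varepsilon_a\varepsilon_b-q)\big)+\nu\big((\varphi(X)-\varphi(X^-))(\varepsilon_a\varepsilon_b-q)\big).$$

Apply (10) to the first term. Then use (8) to replace $\nu^0$ by $\nu$, and remove the minus superscripts. Since $|\varphi|\le\theta$ and $\varphi$ is $1$-Lipschitz, the total error is $O(\mathcal R)$.

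In the second term, $\varphi(X)-\varphi(X^-)$ is always $O(1/N)$. It equals $\zeta/N$ unless $|X|>\theta/2$, an event of probability $O(V/\theta^2)$. By (8), last-spin moments under $\nu$ and $\widehat{\mathbb E}$ differ by $O(\sqrt V+s+N^{-1})$. Altogether,
$$\tau\nu(\varphi(X)Q_{ab})=\nu\big(\varphi(X)(\ell_a+\ell_b)\big)+N^{-1}\widehat{\mathbb E}[\zeta(\varepsilon_a\varepsilon_b-q)]+O(\mathcal R). \tag{17}$$

For $X=\Delta$, take the signed sum of (17) over the four pairs defining $\Delta$. The $\ell$ terms cancel and $\widehat{\mathbb E}\zeta^2=4\kappa$. Hence $\tau\nu(\Delta\varphi(\Delta))=4\kappa/N+O(\mathcal R)$, which is the first claim.

For $X=Q_{cd}$, Lemma 4 gives $\nu(\varphi(X)r_a)=O(N^{-1}+\mathcal R)$. Put $I_a=\mathbf 1\{a\in\{c,d\}\}$. By (9),
$$\widehat{\mathbb E}[\zeta(\varepsilon_a\varepsilon_b-q)]=\kappa I_aI_b+\mathbb E[m^2v](I_a+I_b)+\mathbb E[m^2(m^2-q)].$$
So (17) has the form
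$$\tau\nu(\varphi(X)Q_{ab})=\psi_a+\psi_b+\kappa I_aI_b/N+O(\mathcal R),$$
where, for $a\notin\{c,d\}$, the number $\psi_a$ depends only on the kind of $a$. Put $\psi_*=\sum_a^*\psi_a$. Applying $\sum^*_{b\ne a}$ gives
$$-2\psi_a+\psi_*+\kappa I_a/N=O(\tau/N+\mathcal R).$$
Applying $\sum_a^*$ now gives $\psi_*=\kappa/N$, and hence $\psi_c=\psi_d=\kappa/N$, all up to $O(\tau/N+\mathcal R)$. Therefore
$$\tau\nu(Q_{cd}\varphi(Q_{cd}))=3\kappa/N+O(\tau/N+\mathcal R).$$
Dividing by $\tau$ proves the other two claims. ∎

Define $e(s)=\omega(s+\chi_*)+s^{3/2}+N^{-1}$. Since $\tau>0$, (16) gives $V+\tau k\le C(\chi+s+N^{-1})$. Also $\theta\le\omega$ and $\theta k=\omega\tau k$. Thus $\theta k$, $\theta V$ and the errors in Lemma 10 are all at most
$$C\big(\omega(s+\chi)+N^{-1}\big)\le C\big((\chi-\chi_*)_++e(s)\big).$$

If $\chi<\chi_*$, the first relation of Lemma 10 and $T_\Delta\ge0$ give $\chi_*-\chi\le Ce(s)$. So in all cases
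$$(\chi-\chi_*)_+\le\chi-\chi_*+Ce(s),\qquad T_\Delta\le C\big((\chi-\chi_*)_++e(s)\big).$$

By Lemma 10 and (4), the left side of (14) is at least $\tau k+3w_1\chi_*+w(T_P+T_O)$, up to the errors just bounded. Hence, for a constant $C_0$,
$$\tfrac w2T_O+\tau k-\kappa s\le C_0(\chi-\chi_*)+Ce(s).$$
Let $f(s)=k(s)-N\chi_*s$. Then $\tau f=\tau k-\kappa s$ and $f'/N=\chi-\chi_*$. The number $T_O$ does not depend on $s$. Lemma 9 applies with $\hat\tau=\tau$ and $\Lambda^{-1}\asymp\chi_*$, and gives
$$T_O\le C(\omega\chi_*+\chi_*^{3/2}+N^{-1})\le C(\omega\chi_*+N^{-1}).$$
The last step uses $\chi_*^{1/2}\le\omega$.

Finally, use Lemma 10 at $s=0$, where $V=2\mu\le C\chi_*$ by Section 5. We get $\mu=3\chi_*+O(\omega\chi_*+N^{-1})$, which is (b). ∎

## 7. The lower bound in Theorem 2(a)

Take $s=0$ and any $t\in[0,1]$. We claim that, for $\delta\ge4/N$,
$$\nu(|\Delta|\le\delta)\le C(N\tau_+\mu+N\delta\mu+\delta). \tag{18}$$

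Let $\varphi(x)=\tanh(x/\delta)$ and $\zeta=(\varepsilon_1-\varepsilon_2)(\varepsilon_3-\varepsilon_4)$. Symmetry between sites gives $\nu(\zeta\varphi(\Delta))=\nu(\Delta\varphi(\Delta))$.

The function $x\varphi(x)$ is $2$-Lipschitz and bounded by $|x|$. Take the signed sum of (10) with $F=\varphi(\Delta^-)$, and then use (8). This gives
$$\nu(\zeta\varphi(\Delta^-))=(1-\tau)\nu(\Delta\varphi(\Delta))+O(\mu+N^{-1}).$$
Since $0\le x\varphi(x)\le x^2/\delta$ and $\nu(\Delta^2)\le16\mu$, subtraction gives
$$\nu\big(\zeta(\varphi(\Delta)-\varphi(\Delta^-))\big)\le16\tau_+\mu/\delta+C(\mu+N^{-1}).$$

The integrand on the left is at least $\operatorname{sech}^2(3)\,\zeta^2\mathbf 1\{|\Delta^-|\le2\delta\}/(N\delta)$. Comparability of $\nu$ and $\nu^0$, and independence under $\nu^0$, give
$$\nu\big(\zeta^2\mathbf 1\{|\Delta^-|\le2\delta\}\big)\asymp\nu(|\Delta^-|\le2\delta)\ge\nu(|\Delta|\le\delta).$$
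This proves (18).

Choose $\delta=6\sqrt\mu+4/N$. By Chebyshev's inequality, the left side of (18) is at least $1/2$. Hence
$$1\le C\big(N\tau_+\mu+N\mu^{3/2}+\sqrt\mu+N^{-1}\big).$$
For large $N$, one of the first three terms is bounded below by a positive constant. Each possibility implies the lower bound in (a). Theorem 2 is proved. ∎

## 8. Proof of Theorem 1

On the line, $\tau=1-t$.

**Part 1.** The second-moment estimate is Theorem 2(a) at $t=1$. Let $I_{ab}=\mathbf 1\{|R_{ab}-x|\le\eta N^{-1/3}\}$. Two applications of Cauchy–Schwarz, followed by (18), give
$$\nu(I_{12})^4\le\nu(I_{13}I_{14}I_{23}I_{24})\le\nu(|\Delta|\le4\eta N^{-1/3})\le C\eta .$$

**Part 2.** The susceptibility equals $N\chi(0)=\frac N4\mathbb E\langle\Delta^2\rangle$. At $s=0$, (11) gives
$$\chi(0)=\mu-2\nu(Q_{12}Q_{13})+\nu(Q_{12}Q_{34})=\mu/3+O(\mathcal E).$$
Lemma 3, with $\eta$ arbitrarily small, and $\mu\asymp N^{-2/3}$ show that $\mathcal E=o(\mu)$.

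**Part 3.** Split the integral in (1) at $\tau=N^{-1/3}$. Theorem 2 and $\beta^2\kappa=1$ give
$$N\Phi-\mathbb E\log Z_N=O(1)+\int_{N^{-1/3}}^1\Big(\frac3{4\tau}+O\big(N^{-1/3}\tau^{-2}+1\big)\Big)d\tau=\frac14\log N+O(1).$$

**Other couplings.** We use a multiplicative comparison, as in [HLF, P]. Let $f\ge0$ be a function of at most four replicas, and let $F(x)=\langle f\rangle$ as a function of one coupling $x$. Differentiation gives $|F^{(j)}|\le CN^{-j/2}F$ for $j\le4$. In particular, $F(x)\le F(0)e^{C|x|/\sqrt N}$.

For either coupling law, Taylor's formula now gives
$$\mathbb E_xF(x)=F(0)+\tfrac12F''(0)+O(N^{-2}F(0)).$$
So replacing one coupling multiplies $\mathbb E\langle f\rangle$ by $1+O(N^{-2})$. Replacing all of them changes it by a bounded factor, which transfers Parts 1 and 2.

The fourth derivative of $\log Z_N$ in one coupling is $O(N^{-2})$. The same replacements therefore change $\mathbb E\log Z_N$ by $O(1)$, which transfers Part 3. ∎
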